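\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=30mm]{geometry}

\theoremstyle{plain}
\newtheorem{theorema}{Theorem}
\newtheorem{corol}[theorema]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Gm}{\mathbb G_m}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\GU}{\mathrm{GU}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\CSp}{\mathrm{CSp}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\CO}{\mathrm{CO}}
\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\AAA}{\mathsf A}
\newcommand{\SSS}{\mathsf S}
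\newcommand{\tG}{\widetilde G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\renewcommand{\setminus}{\smallsetminus}

\begin{document}

\title{Galois realizations of simple groups over a fixed finite field}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Fix a prime power $q$. We show that every classical group over $\F_q$ of large enough dimension, in its quasisimple and in its conformal form, is the Galois group of a regular extension of $\Q(t)$. Hence all but finitely many simple groups of Lie type over $\F_q$, and all but finitely many adjoint ones, are Galois groups over $\Q$. This settles a conjecture attributed to Thompson.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A finite group \emph{occurs regularly over $\Q$} if it is the Galois group of an extension of $\Q(t)$ in which $\Q$ is algebraically closed. Our main results are the following.

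\begin{theorema}\label{main1}
For every prime power $q$ there is an integer $n_0(q)$ such that, for $n\ge n_0(q)$, each of the groups
$$\SL_n(q),\quad \SU_n(q),\quad \Sp_n(q)\ (2\mid n),\quad \Omega_n(q)\ (2\nmid nq),\quad \Omega^\pm_n(q)\ (2\mid n)$$
occurs regularly over $\Q$.
\end{theorema}

\begin{theorema}\label{main2}
The same holds for $\GL_n(q)$, $\GU_n(q)$, $\CSp_n(q)$, $\SO_n(q)$ with $2\nmid nq$, and the groups $\CO^\pm_n(q)^\circ$ of proper similitudes.
\end{theorema}

By Hilbert's irreducibility theorem, a group which occurs regularly over $\Q$ is a Galois group over every number field. Belyi \cite{Be} realized the classical groups over the maximal cyclotomic field. The difficulty is to descend to $\Q$. V\"olklein \cite{V1} found that this can become easier when the rank is large compared with $q$, and realized groups $\GL_n(q)$ in that range. A conjecture attributed to Thompson (see \cite{V3,De}) predicts that, for fixed $q$, all but finitely many groups of Lie type over $\F_q$ occur regularly over $\Q$. Whether one reads this for the simple groups or for the adjoint ones, it follows from our theorems.

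\begin{corol}\label{cor}
Fix $q$. With finitely many exceptions, the following groups occur regularly over $\Q$:
\begin{enumerate}[\rm(i)]
\item the finite simple groups of Lie type over $\F_q$;
\item the groups $\mathbf G(\F_q)$, where $\mathbf G$ is an absolutely simple adjoint algebraic group over $\F_q$.
\end{enumerate}
\end{corol}

Many families were known, with far better bounds on the rank than ours. Thompson and V\"olklein \cite{TV} treated symplectic groups. Dettweiler and Reiter \cite{DR}, and V\"olklein \cite{V2}, brought Katz's middle convolution \cite{K2} to bear on the problem and obtained further families of classical groups. Dettweiler \cite{De} computed determinants of convolutions and so reached groups $\SL_n(q)$ of odd dimension, under a congruence condition on $q$. Zywina \cite{Zy} realized families of simple orthogonal groups over prime fields $\F_p$, $p\ge5$. A general account is in \cite{MM}. The earlier results known to us restrict the type, the field, the dimension modulo some integer, or the diagonal automorphisms which come with the simple group. Corollary \ref{cor} has none of these restrictions. It includes, for instance, $\mathrm{PSL}_n(q)$ whatever $\gcd(n,q-1)$ is, and both types of orthogonal groups in every characteristic.

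Our argument has a parallel in the work of Chen, Lubotzky and Tiep \cite{CLT}, who generate each non-abelian finite simple group by a triple with product $1$ and pairwise coprime orders. Attaching different primes to the three members does two things for them. It leaves no maximal subgroup that could contain the triple, and, when the primes avoid the order of the center, it removes the difference between a simple group and its cover. We use one triple for two corresponding purposes: to exclude maximal subgroups, and to remove the determinant and spinor norm obstructions over $\Q$. We do not use their theorem. Our triple has to be rigid, so it comes from Levelt's theorem instead of the character formula. It lies in $\Sp_k(p)$, where $p\mid q$; one member has order $p$, and the semisimple parts of the others have two further prime orders.

The triple serves as the kernel of a multiplicative convolution, an operation developed in \cite{K1,GL}. Coprimality will show that the convolution enlarges the monodromy group and leaves the abelian invariants alone. So we only need \emph{some} irreducible local system over $\Q$ with trivial invariants, and an induced one will do. We induce it from a curve of arbitrary genus, where every finite group is available.

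\smallskip
\textbf{Organization of the paper.} Notation and some questions are in \S\ref{s-not}, and the corollary is deduced in \S\ref{s-cor}. The triple is constructed in \S\ref{s-triple}, where we also outline the proof. The last four sections prove the two theorems together.

\section{Local systems, classical groups, and further questions}\label{s-not}

Let $K$ be a subfield of $\C$. A local system on a smooth $K$-curve, with coefficients in a finite field, is a continuous representation of its \'etale fundamental group. The image is the \emph{arithmetic} monodromy group. The image of the fundamental group over $\overline K$ is the \emph{geometric} monodromy group, and it may be computed topologically over $\C$. We use the same letter for a local system, for its fiber, and for its extension $j_*$ across missing points, whose stalks there are the invariants of local monodromy.

Fix a power $q$ of a prime $p$ and one of the six families in Theorem \ref{main1}. Write $G_n$ for its member of dimension $n$, and $\tG_n$ for the corresponding group in Theorem \ref{main2}. These act on a vector space over $\Lambda$, where $\Lambda=\F_{q^2}$ in the unitary case and $\Lambda=\F_q$ otherwise. In the linear case all references to forms are to be ignored. A similitude of a quadratic space of even dimension is \emph{proper} if it preserves each of the two families of maximal totally singular subspaces over $\overline\F_p$.

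We recall some facts, valid for $n\ge12$; see \cite{KL,Ta}. The group $G_n$ is quasisimple and is the derived group of the isometry group. The index $[\tG_n:G_n]$ does not depend on $n$. An isometry $g$ lies in $G_n$ if and only if its \emph{invariants} are trivial. These are the determinant and, in the orthogonal case, also the spinor norm if $q$ is odd and the Dickson invariant $\rk(g-1)\bmod 2$ if $q$ is even. They are multiplicative in orthogonal sums, and their triviality is unaffected by scaling the form. If $q$ is odd and $g$ preserves a totally singular subspace $L$, its spinor norm is $\det(g|_L)$ times its spinor norm on $L^\perp/L$.

The proof leaves open some natural questions.
\begin{itemize}
\item[(i)] The value of $n_0(q)$ which it gives is very large. Can one take a polynomial in $q$, or even a constant?
\item[(ii)] Does Theorem \ref{main1} hold for the spin groups when $q$ is odd?
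\item[(iii)] Does it hold for all almost simple groups with socle $G_n/Z(G_n)$?
\end{itemize}

\section{Theorems \ref{main1} and \ref{main2} imply Corollary \ref{cor}}\label{section_cor}\label{s-cor}

A quotient of a group which occurs regularly also occurs regularly. For fixed $q$ there are finitely many groups of Lie type of bounded rank, so only classical groups of large dimension matter. The simple ones are the groups $G_n/Z(G_n)$. By Lang's theorem, the adjoint ones are the quotients of the groups $\tG_n$ by their scalars. (For even $q$, types $B_m$ and $C_m$ give isomorphic finite groups.) This proves Corollary \ref{cor}.

In proving the theorems we may use two variables. Indeed, a geometrically irreducible Galois cover of the plane over $\Q$ stays geometrically irreducible over a general $\Q$-rational line, by Bertini's theorem. From now on
$$K:=\Q(u)\subset\C,\qquad u\text{ transcendental}.$$
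It suffices to find a local system on an open subset of $\PP^1_K$ whose arithmetic monodromy group, both over $K$ and over $\overline\Q(u)$, is the desired group.

\section{A coprime triple}\label{s-triple}

The proof has three steps.
\begin{enumerate}[\rm(A)]
\item {\it Find an irreducible local system $V$ on an open subset of $\PP^1_K$ with the desired invariants.} We call it the seed. It is imprimitive, and we can vary its ramification while keeping its rank fixed (\S\ref{s-seed}).
\item {\it Convolve $V$ with the local system $H$ of a coprime triple.} The result $M$ is irreducible, has any prescribed large rank, and has the same invariants as $V$ (\S\S\ref{s-conv}--\ref{s-inv}).
\item {\it No proper subgroup of $G_n$ contains the geometric monodromy group of $M$} (\S\ref{s-gen}).
\end{enumerate}

Choose distinct primes $\ell_1,\ell_2\equiv-1\pmod{4p}$, and put
\begin{equation}\label{e-k}
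m_1=(q^2-1)\frac{\ell_2-1}2,\qquad m_2=(q^2-1)\frac{\ell_1-1}2,\qquad k=m_1(\ell_1-1)=m_2(\ell_2-1).
\end{equation}
Thus $m_i$ is divisible by $q^2-1$ and is prime to $p$. Let $f_i=\Phi_{\ell_i}^{m_i}$, where $\Phi_\ell$ is the cyclotomic polynomial. Both $f_1$ and $f_2$ are self-reciprocal of degree $k$. The polynomials $f_1$, $f_2$ and $z-1$ are pairwise coprime modulo $p$.

\begin{lem}\label{triple}
There is an $\F_p$-local system $H$ of rank $k$ on $\PP^1_\Q\setminus\{0,1,\infty\}$ with the following properties.
\begin{enumerate}[\rm(i)]
\item The local monodromies $h_\infty$ and $h_0$ are conjugate to the companion matrices of $f_1$ and $f_2$, and $h_1$ is a transvection.
\item The geometric monodromy group is absolutely irreducible and preserves a non-degenerate alternating form. The arithmetic group preserves the form up to scalars.
\item Over $\C$, $H$ with its form is the reduction of a $\Z_p$-local system $\widetilde H$ with an alternating form, whose local monodromy at $1$ is a transvection.
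\end{enumerate}
\end{lem}

\begin{proof}
We use Levelt's theorem \cite[\S3]{BH}, which holds over any field: two invertible matrices with coprime characteristic polynomials, whose difference has rank one, generate an absolutely irreducible group and are simultaneously conjugate to the two companion matrices.

Let $C_1,C_2\in\SL_k(\Z)$ be the companion matrices of $f_1,f_2$. The triple
$$h_\infty=C_1,\qquad h_1=C_1^{-1}C_2,\qquad h_0=C_2^{-1}$$
defines $\widetilde H$, and its reduction defines $H$ over $\overline\Q$. Then (i) and absolute irreducibility hold. By Levelt's theorem $\widetilde H\otimes\Q_p$ is self-dual. The invariant form is alternating, because an orthogonal group in characteristic $0$ contains no transvection. Scale it to be integral and nonzero modulo $p$. Its reduction is non-degenerate by irreducibility.

It remains to descend to $\Q$. A tangential base point at $1$ writes the arithmetic fundamental group as the semidirect product of the geometric one with $\Gal(\overline\Q/\Q)$, which normalizes an inertia group at $1$. An element $\sigma$ of the Galois group sends each inertia generator to a conjugate of a generating power. This changes neither $f_1$ and $f_2$ nor the fact that $h_1$ is a transvection. By Levelt's theorem the action of $\sigma$ is therefore induced by a matrix $A_\sigma\in\GL_k(p)$, unique up to scalars. It preserves the line $(h_1-1)H$, and we normalize it to act trivially there. Then $\sigma\mapsto A_\sigma$ is a continuous homomorphism, and it gives the required extension. Each $A_\sigma$ normalizes the geometric group, so it scales the form.
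\end{proof}

For step (C) we need one consequence of the classification of finite simple groups. It is a weak form of \cite[Theorem 7.1]{GS}; see also \cite{HLS}.

\begin{thm}\label{GS}
For every $c$ there is an integer $n_1(c)$ with the following property. Let $n\ge n_1(c)$, and let $G<\GL_n(\overline\F_p)$ be finite, irreducible, primitive and tensor indecomposable. Suppose that $0<\rk(g-1)\le c$ for some $g\in G$. Then $G$ has a normal subgroup $X$ which is either an alternating group on its fully deleted permutation module, or a conjugate of one of $\SL_n(q')$, $\SU_n(q')$, $\Sp_n(q')$, $\Omega_n^{(\pm)}(q')$ for a power $q'$ of $p$.
\end{thm}

\section{Proof of Theorems \ref{main1} and \ref{main2}: The seed}\label{s-seed}

We treat one residue class of $n$ modulo $4k$ at a time. Fix $r_0\ge12$ in this class, and let $W$ be the natural module of $G_{r_0}$.

Choose an involution $\tau\in G_{r_0}$ with $\rk(\tau-1)=2$, and an abelian subgroup $T\le\tG_{r_0}$ which centralizes $\tau$, such that
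$$T=1\ \text{ for Theorem \ref{main1}},\qquad G_{r_0}T=\tG_{r_0}\ \text{ for Theorem \ref{main2}}.$$
This is possible. If $q$ is odd, let $\tau$ be $-1$ on a non-degenerate plane (of square discriminant in the orthogonal case) and $1$ on its complement, and use a maximal torus containing $\tau$. If $q$ is even and the family is linear or unitary, let $\tau$ be a double transposition of (orthonormal) basis vectors, and use the scalings of a fifth basis vector. In the remaining cases let $\tau$ be a Siegel transformation, and use the scalars.

Abelian groups occur regularly over $\Q$ \cite[Chapter 4]{Se}. So there is a homomorphism
$$\kappa:\Gal(\overline K/K)\to T$$
whose restriction to $\Gal(\overline K/\overline\Q(u))$ is surjective. We also view $\kappa$ as a homomorphism on the fundamental group of any $K$-curve.

\begin{lem}\label{curve}
There are a smooth projective geometrically connected $K$-curve $C$, distinct points $P_0,P_1\in C(K)$, and a local system $U$ with fiber $W$ on an open subset of $C$, such that the geometric monodromy group is $G_{r_0}$, every element $\sigma$ of the fundamental group acts through the coset $G_{r_0}\kappa(\sigma)$, and the local monodromy at $P_0$ is $\tau$.
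\end{lem}

\begin{proof}
Let $K'/K$ be the extension cut out by $\kappa$. Embed $\Gamma:=G_{r_0}\rtimes T$ in a symmetric group $\SSS_d$. For $i=0,1$, the extension $K'((\sqrt{x-i}))$ of $K((x-i))$ has group $\langle\tau\rangle\times T\le\SSS_d$, and so defines an \'etale algebra of degree $d$. For $i=2,3,4$, choose \'etale algebras of degree $d$ over $K((x-i))$ whose inertia is generated by a $d$-cycle, a $(d-1)$-cycle and a transposition. By weak approximation and Krasner's lemma, some polynomial of degree $d$ over $K(x)$ has these five algebras as its completions. Its splitting field $L$ has geometric Galois group $\SSS_d$. Hence $\Gal(LK'/K(x))=\SSS_d\times T$.

Embed $\Gamma$ in this product by its inclusion in $\SSS_d$ and its projection to $T$. The fixed field of $\Gamma$ is the function field of a curve $C$, which is geometrically connected since $\Gamma$ maps onto $T$. The extension $LK'/K(C)$ has group $\Gamma$ and geometric group $G_{r_0}$, and its constant field extension is given by $\kappa$. Above each of $x=0,1$ there is a place of $LK'$ whose decomposition group lies in $\Gamma$ and whose inertia group is $\langle\tau\rangle$. These places lie over $K$-points $P_0,P_1$ of $C$. Now let $\Gamma$ act on $W$.
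\end{proof}

Induction from $C$ to $\PP^1$ could spoil the invariants through the sign of the permutation of the sheets. We remove this sign by a variant of Hilbert's construction of polynomials with square discriminant.

\begin{lem}\label{map}
There is a $K$-morphism $\varphi:C\to\PP^1$, of degree $e\ge5$ with $e\equiv1\pmod{4k}$, whose arithmetic monodromy group lies in $\AAA_e$, and whose fiber over $0$ is reduced, contains $P_0$, and contains no other branch point of $U$.
\end{lem}

\begin{proof}
Let $e_1\equiv1\pmod{4k}$ be a large square. The linear system $|e_1P_1-P_0|$ is very ample. A general $K$-rational member is reduced and avoids $P_0$, $P_1$ and the branch points of $U$. It gives a function $x\in K(C)$ with polar divisor $e_1P_1$ whose fiber over $0$ is as required.

Let the squarefree polynomial $D\in K[x]$ represent the discriminant of $K(C)/K(x)$. Then $D(0)\ne0$. The completion of this extension at $\infty$ is defined by a polynomial $Y^{e_1}-cx$. Its discriminant is a square, since $e_1$ is an odd square. So $D$ has even degree, and we may take it monic.

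Choose a square $e_2\equiv1\pmod{4k}$ such that $2j:=e_2-1-\deg D>\deg D$. For $s\in\Q^\times$ put
$$\varphi=\varphi(x):=e_2\int_0^xD(y)(y-s)^{2j}\,dy,$$
a monic polynomial of degree $e_2$. Write $\mathrm N$ for the norm of $K(x)/K(\varphi)$. Modulo squares, the discriminant of this extension is $\mathrm N(\varphi'(x))=\mathrm N(D)$. By transitivity, the discriminant of $K(C)/K(\varphi)$ is $\mathrm N(D)^{e_1}\mathrm N(D)$, a square. The degree is $e=e_1e_2$.

Let $Z\subset\C^\times$ consist of the finite branch values of $x$ and the finite values of $x$ at the branch points of $U$ other than $P_0$. It contains the roots of $D$. So it suffices to choose $s$ with $\varphi(z)\ne0$ for all $z\in Z\cup\{s\}$. For $z\in Z$, the value $\varphi(z)$ is a polynomial in $s$ whose coefficients are nonzero multiples of the moments $\int_0^zD(y)y^i\,dy$, $0\le i\le2j$. These do not all vanish, since $\overline{D}$ agrees on the segment $[0,z]$ with a polynomial of degree $\deg D$. The value $\varphi(s)$ is a polynomial in $s$ with leading coefficient $e_2\int_0^1y^{\deg D}(1-y)^{2j}dy\ne0$. Hence all but finitely many $s$ will do.
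\end{proof}

Put $r=r_0e$, so that $r\equiv r_0\pmod{4k}$. As $e$ is odd, the orthogonal sum $W^e$ is the natural module of $G_r$. We let $T$ act on it diagonally. Let $\Delta=\{t\in\C:|t-1|<1/10\}$.

\begin{prop}\label{seed}
For every sufficiently large multiple $\delta$ of $4$ there are a finite $K$-subscheme $B\subset\PP^1$ with $B(\C)\subset\Delta$, and a local system $V$ with fiber $W^e$ on $\PP^1_K\setminus B$, such that:
\begin{enumerate}[\rm(i)]
\item every element $\sigma$ of the fundamental group acts through the coset $G_r\kappa(\sigma)$;
\item the geometric monodromy group contains $G_{r_0}^e$ and is absolutely irreducible;
\item the local monodromies $v_b$ satisfy $\sum_{b\in B(\C)}\rk(v_b-1)=\delta$.
\end{enumerate}
\end{prop}

\begin{proof}
Start with $V'=\varphi_*U$. Each $\sigma$ acts through $(G_{r_0}\wr\AAA_e)\kappa(\sigma)$. The wreath product is perfect, so it lies in $G_r$, and (i) holds. The local monodromy at $0$ is $(\tau,1,\dots,1)$. Its conjugates under the stabilizer of the first sheet generate $G_{r_0}\times1\times\dots\times1$, because $G_{r_0}$ is quasisimple. The sheets are permuted transitively, so (ii) holds.

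After a change of coordinate fixing $0$, we may assume that $V'$ is unramified at $\infty$. Let $\delta_0$ be the sum in (iii) for $V'$. Take $\psi\in\Q[x]$ of degree $4j_1$, with $j_2$ double roots and all other roots simple. Scale $\psi$ so that none of its nonzero critical values is a branch point of $V'$. Since $\psi$ is totally ramified at $\infty$, where $V'$ is unramified, $V=\psi^*V'$ has the same geometric monodromy group as $V'$. It satisfies (i), and the sum in (iii) is $4(j_1\delta_0-j_2)$. Letting $0\le j_2\le2j_1$, we obtain all large multiples of $4$. Finally $V$ is unramified at $\infty$, so a change of coordinate $x\mapsto1+\epsilon x$ with small $\epsilon\in\Q^\times$ moves its branch points into $\Delta$.
\end{proof}

Given a large $n\equiv r_0\pmod{4k}$, we fix $V$ as in Proposition \ref{seed} with
\begin{equation}\label{e-n}
n=r+k\delta.
\end{equation}
Note that $r$ does not depend on $n$. From now on we write $B$ also for $B(\C)$.

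\section{Proof of Theorems \ref{main1} and \ref{main2}: Convolution}\label{s-conv}

On $\Gm\times\Gm$, with coordinates $(t,y)$, consider the sheaf $\cE=V(ty)\otimes_{\F_p}H(y)$. Let $\pi$ be the projection to $t$, and let $\cE_t$ be the restriction of $\cE$ to a geometric fiber. By Lemma \ref{triple}(i),
\begin{equation}\label{e-clean}
\text{the local monodromies of $\cE_t$ at $y=0$ and $y=\infty$ have no eigenvalue $1$.}
\end{equation}
For $t\notin B$ the singular points $y=1$ and $y=b/t$ of $\cE_t$ are distinct. By \eqref{e-clean}, the only nonzero cohomology of $\cE_t$ is $H^1_c(\Gm,\cE_t)=H^1(\Gm,\cE_t)$. The Euler characteristic formula gives its dimension as $r+k\delta=n$. In the same way, the Galois module $F:=H^1_c(\Gm,H)$ has dimension $1$. We define a local system of rank $n$ on $\mathbb G_{m,K}\setminus B$ by
$$M:=R^1\pi_!\cE\otimes F^{-1}.$$

By Poincar\'e duality, cup product gives non-degenerate pairings on $H^1_c(\Gm,\cE_t)$ and on $F$. Cup product in degree $1$ is skew, and the form on $H$ is alternating. So $M$ carries a non-degenerate form with the same symmetry as the form on $V$. The factor $F^{-1}$ cancels the Tate twist and the multiplier of $H$. Thus $\sigma$ scales the form on $M$ by the multiplier of $\kappa(\sigma)$.

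Let $G$ be the geometric monodromy group of $M$. It is generated by local monodromies $g_0$, $g_b$ ($b\in B$) and $g_\infty$ with product $1$. We choose them so that the $g_b$ generate the image $G_\Delta$ of $\pi_1(\Delta\setminus B)$. The next two lemmas follow the pattern of \cite{K1,GL}. We give proofs, since our coefficients are finite.

\begin{lem}\label{irr}
\begin{enumerate}[\rm(i)]
\item The composition factors of $M$ under $\pi_1(\Delta\setminus B)$ are $V$, once, and trivial modules.
\item $G$ is absolutely irreducible.
\item $\rk(g_b-1)=\rk(v_b-1)$ for all $b\in B$.
\end{enumerate}
\end{lem}

\begin{proof}
Work over $\C$, with coefficients in $\overline\F_p$. In the coordinates $(ty,y)$ the sheaf $\cE$ is an external product, so $\cE[2]$ is perverse. By \eqref{e-clean},
$$\cK:=R\pi_!\cE[2]=R\pi_*\cE[2].$$
As $\pi$ is affine, $\cK$ is perverse. Off $B$ it is $M[1]$.

Let $\Delta'=\{|y-1|<1/2\}$. For $t\in\Delta$ the points $b/t$ are distinct and lie within $1/4$ of $1$. Hence the direct images to $\Delta$, with proper supports, of $\cE$ on $\Delta\times(\Gm\setminus\Delta')$ and of $V(ty)$ on $\Delta\times\Delta'$ have constant cohomology sheaves. Since $h_1$ is a transvection, $H|_{\Delta'}$ has a constant subsheaf with quotient $j_!\overline\F_p$, where $j$ is the inclusion of $\Delta'\setminus\{1\}$. In turn, $j_!\overline\F_p$ is the kernel of the restriction of the constant sheaf to $y=1$, and there $V(ty)=V(t)$. So, in the Grothendieck group of perverse sheaves on $\Delta$, the classes of $\cK$ and $V[1]$ differ by a multiple of the constant sheaf. The object $V[1]$ is simple on $\Delta$, because $\pi_1(\Delta\setminus B)$ maps onto $\pi_1(\PP^1\setminus B)$. This proves (i). It also shows that exactly one composition factor of $\cK$ is not lisse on $\Gm$.

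Let $\cL$ be a rank one local system on $\Gm$. The K\"unneth formula gives
$$R\Gamma_c(\Gm,\cK\otimes\cL)=R\Gamma_c(\Gm,V\otimes\cL)[1]\otimes R\Gamma_c(\Gm,H\otimes\cL^{-1})[1],$$
and the same holds without supports. As $V$ and $H$ are irreducible of rank $>1$, these complexes are concentrated in degree $0$. A subobject $\cL^{-1}[1]$ of $\cK$ would give $H^{-1}(\Gm,\cK\otimes\cL)\ne0$, and such a quotient would give $H^1_c(\Gm,\cK\otimes\cL)\ne0$. So $\cK$ has no nonzero lisse subobject or quotient. A simple subobject must then be the non-lisse factor, and the quotient by it is lisse, hence zero. Thus $\cK$ is simple, which gives (ii).

It follows that $\cK$ is the middle extension of $M[1]$. Its vanishing cycles at $b$ therefore have dimension $\rk(g_b-1)$. This dimension is additive on the Grothendieck group and vanishes on constant sheaves, so (iii) follows.
\end{proof}

Let $\mathcal D$ be a decomposition group at $t=0$, and let $V_0$ be the fiber of $V$ at $0$.

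\begin{lem}\label{local}
There is a $\mathcal D$-stable orthogonal decomposition $M=M^{g_0}\perp N$ such that:
\begin{enumerate}[\rm(i)]
\item $M^{g_0}\cong V_0$ as $\mathcal D$-modules, by a map which preserves the forms up to a scalar;
\item on $N$, the element $g_0$ has $\delta$ Jordan blocks of size $m_1$ for each primitive $\ell_1$-th root of unity, and no other blocks.
\end{enumerate}
The Jordan form of $g_\infty$ is the same as that of $g_0$, with $(\ell_2,m_2)$ in place of $(\ell_1,m_1)$.
\end{lem}

\begin{proof}
Let $0<|t|<1/4$, and put $I=\{0<|y|<2\}$ and $O=\{|y|>2\}$. The sheaf $V(ty)$ is constant on $|y|\le2$. On the circle $|y|=2$ the monodromy of $\cE_t$ has no eigenvalue $1$, so the cohomology of this circle vanishes. Hence
$$H^1_c(\Gm,\cE_t)=H^1_c(I,\cE_t)\oplus H^1_c(O,\cE_t).$$
The summands are orthogonal, since their supports are disjoint.

The first summand is $V_0\otimes H^1_c(I,H)=V_0\otimes F$, with the tensor product form, and $g_0$ acts trivially on it. The definition of $\cE$ makes sense at $t=0$ too, and the stalk of $R^1\pi_!\cE$ there is $V_0\otimes F$. The inclusion of the first summand is the specialization map from this stalk. It is therefore $\mathcal D$-equivariant.

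On $O$, the sheaf $H$ is a local system of free rank one modules over $\F_p[z]/(f_1)$, with monodromy $z^{\pm1}$. In the coordinate $x=ty$, the second summand is
$$H^1_c\bigl(\{|x|>2|t|\},\,V(x)\otimes H(x/t)\bigr).$$
It is a module over $R=\Lambda[z]/(f_1)$, and turning $t$ once around $0$ acts on it as $z^{\pm1}$. The complex $R\Gamma_c$ in question is perfect over $R$. Its derived reduction to any residue field of $R$ computes the cohomology of a rank one twist of $V$ on an annulus containing $B$. That cohomology lies in degree $1$ and has dimension $\delta$. So the second summand is free of rank $\delta$ over $R$.

This proves (ii), and shows that the first summand is all of $M^{g_0}$. The same argument applies for large $|t|$, with $h_0$ in place of $h_\infty$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}: Forms and invariants}\label{s-inv}

\subsection{Symplectic and orthogonal groups in characteristic $2$}
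Here the form on $M$ is symmetric. It is alternating, since $x\mapsto\sqrt{\langle x,x\rangle}$ is a $G$-invariant linear form. For the same reason, at most one $G$-invariant quadratic form has this polarization. If there is one, then any similitude which normalizes $G$ scales it by its multiplier.

\begin{lem}\label{quad}
Let $q$ be even.
\begin{enumerate}[\rm(i)]
\item In the orthogonal case, $G$ preserves a quadratic form with polarization $\langle\ ,\ \rangle$. Its restriction to $M^{g_0}$ is a multiple of the quadratic form on $V_0$.
\item In the symplectic case, $G$ preserves no quadratic form with this polarization.
\end{enumerate}
\end{lem}

\begin{proof}
(i) Lift the quadratic space $V$ to a free quadratic module $(\widetilde V,\widetilde Q)$ over the Witt ring $\Z_q$. Recall Wall's parametrization \cite[Chapter 11]{Ta}. An isometry $v$ corresponds to the subspace $Y=(1-v)V$ together with a non-degenerate bilinear form $\beta$ on $Y$ satisfying $\beta(w,w)=Q(w)$. One recovers $vx$ as $x-w$, where $w\in Y$ satisfies $\beta(w,\cdot)=\langle x,\cdot\rangle|_Y$. Lift $Y$ to a direct summand $\widetilde Y$, and lift $\beta$ to a form with $\tilde\beta(w,w)=\widetilde Q(w)$. The same formula defines an isometry lifting $v$. Its fixed module $\widetilde Y^\perp$ reduces to the fixed space of $v$.

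Do this for each $v_b$. As $\pi_1(\C\setminus B)$ is free, we obtain a topological local system $\widetilde V$ on $\C\setminus B$. For both $\widetilde V$ and $\widetilde H$, the extension $j_*$ to $\Gm$ commutes with reduction modulo $2$. The cohomology of $\cE_t$ lies in degree $1$. Hence the modules
$$\widetilde M_t=H^1_c\bigl(\Gm,\widetilde V(ty)\otimes\widetilde H(y)\bigr)$$
form a local system of free $\Z_q$-modules which lifts $M$ over $\C$. Cup product is a symmetric form on $\widetilde M$, and it is even because its reduction is alternating. Then $x\mapsto\frac12\langle x,x\rangle\bmod2$ is the required quadratic form. For small $t$, the submodule of classes supported in $I$ is $\widetilde V_0\otimes H^1_c(I,\widetilde H)$, and the second factor is unimodular of rank one. This gives the second assertion.

(ii) Consider the larger family $H^1_c(\Gm,V(s+ty)\otimes H(y))$. It is a local system on
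$$\{(s,t)\in\C^2: s\notin B,\ t\ne0,\ s+t\notin B\},$$
which is a fiber bundle over $\C\setminus B$. Its monodromy group preserves cup product and normalizes the monodromy group $G$ of the fiber $s=0$. So it would preserve a $G$-invariant quadratic form with the given polarization. Take $t$ to be a small positive continuous function of $s$. As in Lemma \ref{local}, the classes supported in $I$ form a non-degenerate local subsystem $V_s\otimes F$. Thus $V$ would have a geometrically invariant quadratic form with non-degenerate polarization. This is impossible, since its monodromy group contains $\Sp_{r_0}(q)^e$.
\end{proof}

\subsection{The general case}
Now $M$ carries a form of the same kind as $V$ in every case. The choice \eqref{e-k} ensures that $N$ contributes nothing to the invariants.

\begin{lem}\label{harmless}
Let $A$ be a similitude of $N$ which normalizes $\langle g_0|_N\rangle$.
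\begin{enumerate}[\rm(i)]
\item In the orthogonal case, $N$ has plus type and $A$ is proper.
\item If $A$ is an isometry, then its invariants are trivial.
\end{enumerate}
\end{lem}

\begin{proof}
Write $m=m_1$ and $Ag_0A^{-1}=g_0^c$, with $c$ prime to $p\ell_1$. Let $w$ be the unipotent part of $g_0$, and put $N_i=(w-1)^iN$. By Lemma \ref{local}(ii), for $0\le i<m$ the map $(w-1)^i$ identifies $N/N_1$ with $N_i/N_{i+1}$. These spaces have even dimension $d=(\ell_1-1)\delta$. If $A$ acts as $\bar A$ on $N/N_1$, then it acts as $c^i\bar A$ on $N_i/N_{i+1}$. Since $(q^2-1)\mid m$,
$$\det A=(\det\bar A)^m\,c^{dm(m-1)/2}=1.$$
Only the orthogonal case remains.

Suppose $q$ is odd, so that $8\mid m$. The $A$-stable subspace $N_{m/2}$ is also the kernel of $(w-1)^{m/2}$, so it is its own orthogonal complement. This proves (i). The determinant of $A$ on $N_{m/2}$ is $(\det\bar A)^{m/2}$ times a power of $c^d$. It is a square, and (ii) follows.

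Suppose $q$ is even. The semisimple part of $g_0$ has no nonzero fixed vector in $N$, and its eigenspaces over $\overline\F_2$ have even dimension $m\delta$. Each pair of reciprocal irreducible factors of its characteristic polynomial contributes a hyperbolic summand. Each self-reciprocal factor contributes the trace of a Hermitian form of even rank, which is again hyperbolic. So $N$ has plus type. Choose one eigenvalue from each pair $\{\zeta,\zeta^{-1}\}$, and let $L$ be the sum of the chosen eigenspaces. It is maximal totally singular. As $A$ permutes the eigenspaces, $L\cap AL$ has even codimension in $L$. So $A$ is proper, which for an isometry means that its Dickson invariant is trivial.
\end{proof}

By Lemmas \ref{local}, \ref{quad} and \ref{harmless}(i), $M$ has the same type as $V$ in the even-dimensional orthogonal case. So in all cases $M$ is the natural module of $G_n$.

\begin{prop}\label{upper}
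We have $G\le G_n$. The arithmetic monodromy group of $M$ lies in $\tG_n$, and an element $\sigma$ of the fundamental group acts through $G_n$ if and only if $\kappa(\sigma)\in G_{r_0}$.
\end{prop}

\begin{proof}
Lemma \ref{harmless} gives $g_0\in G_n$. By Lemma \ref{irr}, each $g_b$ has determinant $1$, and it has trivial Dickson invariant in the orthogonal case with $q$ even.

In the orthogonal case with $q$ odd, let $L$ be a maximal totally singular $G_\Delta$-submodule of $M$. The self-dual factor $V$ occurs only once in $M$, and $M/L^\perp$ is dual to $L$. So all composition factors of $L$ are trivial. Every submodule of $L^\perp/L$ is non-degenerate, by maximality of $L$. Hence $L^\perp/L$ is the orthogonal sum of a trivial module and a copy of $V$, whose form is a multiple of the given one by absolute irreducibility. Since $v_b\in G_r$, the spinor norm of $g_b$ is trivial. This proves $G\le G_n$.

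The fundamental group is the product of its geometric subgroup and $\mathcal D$, so we may assume $\sigma\in\mathcal D$. On $M^{g_0}\cong V_0$ it acts through $G_r\kappa(\sigma)$, and on $N$ it acts as in Lemma \ref{harmless}. So its image lies in $\tG_n$, with the same multiplier as $\kappa(\sigma)$. If this multiplier is $1$, the invariants of $\sigma$ on $M$ are those of $\kappa(\sigma)$ on $W^e$. They equal its invariants on $W$, because $e\equiv1\pmod{2(q^2-1)}$.
\end{proof}

\section{Proof of Theorems \ref{main1} and \ref{main2}: Generation}\label{s-gen}

\begin{prop}\label{big}
If $n>\max(r^2,n_1(r))$, then $G=G_n$.
\end{prop}

\begin{proof}
We work over $\overline\F_p$. By Lemma \ref{irr}, $G$ is irreducible, each $\rk(g_b-1)$ is at most $r$, and these ranks add up to $\delta>0$.

\smallskip
Suppose $G$ is imprimitive, permuting $l\ge2$ summands of dimension $n/l$. Consider a cycle of $g_0$ on the summands, of length $p^ij$ with $p\nmid j$. On the sum of the summands in this cycle, all Jordan blocks of $g_0$ have size divisible by $p^i$, and the Jordan form is unchanged on multiplying by a $j$-th root of unity. By Lemma \ref{local} the block sizes are prime to $p$, so $i=0$. The eigenvalues are $\ell_1$-th roots of unity, so $j\in\{1,\ell_1\}$. The blocks for the eigenvalue $1$ differ in size from the others, so $j=1$. Thus $g_0$ fixes every summand, and so does $g_\infty$.

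Let $g_b$ have $l-a_b$ cycles on the summands. Then $\rk(g_b-1)\ge a_bn/l$. The action on the summands is transitive, so the Riemann--Hurwitz formula gives $\sum_ba_b\ge2l-2$. Hence $\delta\ge n$, contrary to \eqref{e-n}.

\smallskip
Suppose $G$ preserves a decomposition $M_1\otimes M_2$ with $1<\dim M_1\le\dim M_2$. If $g_b$ moved the line spanned by some $x\in M_1$, it would fix no nonzero vector of $x\otimes M_2$. Then $\rk(g_b-1)\ge\sqrt n>r$, which is false. So $G$ acts on the lines of $M_1$ through the cyclic group generated by $g_0$. It therefore fixes a line of $M_1$, contrary to irreducibility.

\smallskip
Now $G$ has a normal subgroup $X$ as in Theorem \ref{GS}. Suppose $X$ is alternating. Then $g_0$ is a scalar multiple of a permutation. On the fully deleted permutation module, the Jordan blocks of a permutation for eigenvalues other than $1$ have $p$-power size. But $g_0$ has blocks of size $m_1$ for at least two eigenvalues, and $m_1>1$ is prime to $p$. This is a contradiction.

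\smallskip
So $X$ is classical, and $G/X$ is solvable. The last term of the derived series of $G_\Delta$ therefore lies in $X$. By Lemma \ref{irr}(i) and Proposition \ref{seed}(ii), for every $h\in G_{r_0}$ there is an element $x\in X$ with
\begin{equation}\label{e-tr}
\Tr(x)=\Tr(h)+n-r_0,\qquad \Tr(x^{-1})=\Tr(h^{-1})+n-r_0.
\end{equation}
Since $X\le G_n$, the traces of $X$ generate exactly $\Lambda$.

Consider the identity $\Tr(x^{-1})=\alpha(\Tr x)$, where $\alpha$ is an automorphism of the trace field. It holds on a special linear group for no $\alpha$, on a unitary group just for the involution, and on a symplectic or orthogonal group just for $\alpha=1$. If it holds on $G_n$ then it holds on $X$. If it holds on $X$ then it holds on $G_{r_0}$, by \eqref{e-tr}. So $X=G_n$ in the linear and unitary cases. In the other cases $X$ is symplectic or orthogonal over $\F_q$. By uniqueness of its invariant form, either $X=G_n$, or $q$ is even and $X=\Omega^\pm_n(q)<\Sp_n(q)=G_n$. In the latter case $G$ preserves the quadratic form of $X$, contrary to Lemma \ref{quad}(ii).
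\end{proof}

Let $n\equiv r_0\pmod{4k}$ be large. By Propositions \ref{upper} and \ref{big}, the arithmetic monodromy group of $M$ lies between $G_n$ and $\tG_n$, and its quotient by $G_n$ is isomorphic to $G_{r_0}T/G_{r_0}$. By the choice of $\kappa$, this holds both over $K$ and over $\overline\Q(u)$. If $T=1$, the group is $G_n$. If $G_{r_0}T=\tG_{r_0}$, it is $\tG_n$, because $[\tG_n:G_n]=[\tG_{r_0}:G_{r_0}]$. By \S\ref{s-cor}, both groups occur regularly over $\Q$. There are finitely many families and finitely many residue classes modulo $4k$, and $k$ depends only on $q$. Theorems \ref{main1} and \ref{main2} follow. \qed

\end{document}
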